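\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\TG}{\mathbb{T}^d_\Gamma}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bLa}{\mathbf{\Lambda}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
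\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Standing gravity water waves over an arbitrary bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Lyapunov center theorem for gravity water waves over an arbitrary periodic Lipschitz bottom, in any dimension. For almost every water level, each simple linear mode is continued by smooth time-periodic solutions, for a set of amplitudes of density one at zero. To our knowledge, the existence of standing waves over a non-flat bottom was open even for two-dimensional fluids.
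\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with time-periodic solutions of the gravity water wave equations on a flat torus $\TG=\R^d/\Gamma$, $d\geq1$,
\begin{equation}\label{ww}
\begin{cases}
\eta_t=G(h+\eta)\psi,\\[2pt]
\psi_t=-\eta-\dfrac12|\nabla\psi|^2+\dfrac{(G(h+\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}+\mathfrak c.
\end{cases}
\end{equation}
The fluid fills the part of a fixed container $\Omega\subset\TG\times\R$ below the surface $y=h+\eta(t,x)$. The function $\psi$ is the trace of the velocity potential, $G$ is the Dirichlet--Neumann operator, and the Bernoulli constant $\mathfrak c$ has no effect on the velocity field. Every eigenfunction $G(h)e=\lambda e$ with $\lambda>0$ gives a solution $\eta=\cos(\sqrt\lambda\,t)e(x)$ of the linearized equations. Our aim is to continue these modes to exact solutions of \eqref{ww}, whatever the shape of the bottom.

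In finite dimension this is Lyapunov's center theorem. For water waves, formal series were computed by Penney--Price \cite{PP} and Tadjbakhsh--Keller \cite{TK} for $d=1$, by Verma--Keller \cite{VK} for a rectangular basin, and by Moiseev \cite{Moi} for general containers. They underlie the engineering theory of sloshing \cite{FT}; see \cite{RW} for three-dimensional computations. An existence proof must overcome two obstacles. The equations are quasi-linear, and the numbers $\ell^2\lambda-\lambda_j$, with $\lambda_j$ in the spectrum of $G(h)$, are small divisors.

The first existence theorem is due to Plotnikov--Toland \cite{PT}, for $d=1$ and a flat bottom. Iooss--Plotnikov--Toland \cite{IPT} treated infinite depth, and Alazard--Baldi \cite{AB} added surface tension. Still for $d=1$, Berti--Montalto \cite{BM} and Baldi--Berti--Haus--Montalto \cite{BBHM} constructed quasi-periodic standing waves, the latter for pure gravity and most values of a constant depth. For $d=2$, steady traveling waves were found by Craig--Nicholls \cite{CN} and Iooss--Plotnikov \cite{IP}. Recently Feola--Montalto--Terracina \cite{FMT} obtained quasi-periodic traveling waves over a flat bottom in any dimension. They use conservation of momentum and wave vectors of distinct lengths, which excludes standing waves. Over a periodic bottom there are results on the linear problem \cite{CGLS} and on steady currents \cite{CG}, but we know of none on nonlinear standing waves.

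The small divisor proofs just mentioned conjugate the linearized operator to constant coefficients, up to a regularizing remainder, and work with the explicit dispersion relation. For a general bottom the linear frequencies are unknown and momentum is not conserved. For $d\geq2$ even the principal symbol keeps its dependence on $x$.

Our starting point is the method used by Sun--Li \cite{SL} for the relativistic Schr\"odinger equation, which builds on Bambusi--Gr\'ebert--Maspero--Robert \cite{BGMR}. A perturbation of order $1/2$ is averaged in the algebra of pseudo-differential operators. Each step gains half a derivative, and the smoothing remainder then pays for non-resonance conditions that lose derivatives. For gravity waves in Lagrangian coordinates, the \emph{whole} generator has order $1/2$. We may therefore treat all of it as the perturbation and average in time only. This needs no information on the eigenfunctions.

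The proof has two steps. First, the averaging produces an elliptic operator in space and time that commutes with the linearized operator, in a generalized sense and up to a smoothing error (Theorem \ref{reg}). Second, this operator turns $L^2$ bounds for truncations of the linearized operator into tame estimates for its inverse (Proposition \ref{inv}), and a Nash--Moser iteration applies. The $L^2$ bounds hold for most $h$ because the eigenvalues of the truncations can be made to increase with $h$.

\begin{rem}
Several other ingredients are known. Sublinear dispersion was exploited in \cite{Mon,BBHM,FMT}. The good unknown comes from \cite{Lan}, the straightening of the transport term from \cite{PT,IPT}, and the measure estimate by monotone eigenvalues from \cite{BB}. Fixing the action and treating the frequency as a multiplier is classical \cite{Mos}. Lemma \ref{tame} is a quantitative form of the device of obtaining regularity from translation invariance \cite{EM,Ang}.
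\end{rem}

\begin{rem}
We do not treat stability, quasi-periodic motion, or multiple eigenvalues that cannot be separated by a symmetry. The solid boundary must stay below the free surface, apart from the vertical walls in Corollary \ref{tank}.
\end{rem}

Section 2 states the results. Section 3 introduces a class of operators for which tame estimates are automatic. The averaging is carried out in Section 4 and the Nash--Moser iteration in Section 5. Section 6 concludes the proof. Appendix A studies the linear frequencies, and Appendix B contains technical lemmas.

Notations: $A\lesssim B$ means $A\le CB$, where $C$ may depend on the container, on the chosen mode and on the Sobolev index. We write $|D|=(-\Delta_x)^{1/2}$, and $\mathrm B(X,Y)$ for the bounded operators from $X$ to $Y$.

\section{Main results}

\subsection{Function spaces and the Dirichlet--Neumann operator}

Let $\T=\R/2\pi\Z$ and let $\Gamma^*$ be the dual lattice of $\Gamma$. Both tori carry the normalized Lebesgue measure, and $\la\cdot,\cdot\ra$ is the $L^2$ product. The space $H^s=H^s(\T\times\TG)$ has the norm
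\[
\|f\|_s^2=\sum_{(\ell,\xi)\in\Z\times\Gamma^*}\la\ell,\xi\ra^{2s}|\hat f(\ell,\xi)|^2,\qquad \la\ell,\xi\ra=(1+\ell^2+|\xi|^2)^{1/2},
\]
and $\Pi_N$ is the projection on the modes $\la\ell,\xi\ra\le N$. In tuples of functions and numbers, the numbers are treated as constant functions.

\begin{defn}
The Fr\'echet space $S^m$ consists of the smooth functions $a$ on $\T\times\TG\times\R^d$ with $|\partial_{t,x}^\alpha\partial_\xi^\gamma a|\le C_{\alpha\gamma}\la\xi\ra^{m-|\gamma|}$. The operator $\Op(a)$ acts at each fixed $t$ by $\Op(a)e^{\ii\xi\cdot x}=a(t,x,\xi)e^{\ii\xi\cdot x}$.
\end{defn}

We use the standard calculus \cite[Section 18.1]{Hor}. Composition is given by a continuous bilinear map $\#:S^m\times S^{m'}\to S^{m+m'}$, and $a\#a'-aa'$ is continuous with values in $S^{m+m'-1}$. The norm of $\Op(a):H^{s+m}(\TG)\to H^s(\TG)$ is bounded by a seminorm of $a$.

Given smooth functions $f>0$ and $\psi$ on $\TG$, let $\Phi$ minimize the Dirichlet integral on $\Omega\cap\{y<f(x)\}$ among the $H^1$ functions with $\Phi(x,f(x))=\psi(x)$. Thus $\Phi$ is harmonic and satisfies the Neumann condition on $\partial\Omega$ in the weak sense. Then
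\[
G(f)\psi=(\Phi_y-\nabla f\cdot\nabla_x\Phi)|_{y=f},\qquad \la G(f)\psi,\psi\ra=\int|\nabla_{x,y}\Phi|^2 .
\]
We write $G_h$ when $f$ is the constant $h$.

\subsection{Main results}

The container satisfies the following conditions.

\textbf{(C1)}: $\Omega$ is a connected open set with Lipschitz boundary, and for some $H\geq0$,
\[
\TG\times(0,\infty)\subset\Omega\subset\TG\times(-H,\infty).
\]

\textbf{(C2)}: $\mathcal G$ is a finite group of isometries of $\TG$ preserving $\Omega$, and $\chi:\mathcal G\to\{\pm1\}$ is a character. We set $L^2_\chi=\{e\in L^2(\TG):e\circ g=\chi(g)e\text{ for all }g\in\mathcal G\}$.

Condition (C1) allows steps, overhangs and fixed submerged bodies of any size. Condition (C2) is no restriction, since $\mathcal G$ may be trivial. It only serves to separate multiple eigenvalues.

Comparing Dirichlet integrals on the three domains in (C1) gives
\begin{equation}\label{comp}
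|D|\tanh(h|D|)\le G_h\le|D|\tanh((h+H)|D|).
\end{equation}
Hence $0\le G_h-|D|\tanh(h|D|)\le C_he^{-h|D|}$. By the Cauchy--Schwarz inequality the Fourier matrix of this difference decays exponentially, so it has a smooth kernel. In particular $G_h-|D|$ is smoothing, and $G_h$ has discrete spectrum and smooth eigenfunctions.

\begin{thm}\label{main}
Assume \textup{(C1)} and \textup{(C2)}. For almost every $h>0$ the following holds. Let $\lambda>0$ be any simple eigenvalue of $G_h$ on $L^2_\chi$, with real normalized eigenfunction $e$. There is a Borel set $\mathcal E\subset(0,1)$ with
\begin{equation}\label{dens}
\lim_{\rho\to0}\rho^{-1}\meas\big(\mathcal E\cap(0,\rho)\big)=1
\end{equation}
such that for each $\eps\in\mathcal E$ the system \eqref{ww}, with some $\mathfrak c=O(\eps^2)$, has a $C^\infty$ solution
\begin{align*}
\eta&=\eps\cos(\omega t)\,e(x)+\eps^2\eta_\eps(\omega t,x),\\
\psi&=-\eps\lambda^{-1/2}\sin(\omega t)\,e(x)+\eps^2\psi_\eps(\omega t,x),
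\end{align*}
with $\omega=\sqrt\lambda+O(\eps)$ and $\int\eta\,dx=0$. The functions $\eta_\eps$ and $\psi_\eps$ are respectively even and odd in time, and stay bounded in $C^\infty(\T\times\TG)$. Moreover, $\omega,\eta_\eps,\psi_\eps$ have asymptotic expansions to all orders in powers of $\eps$.
\end{thm}

By reflection we obtain nonlinear sloshing modes in tanks, with no spectral assumption.

\begin{cor}\label{tank}
Consider the tank $\{0<x_i<L_i,\ y>\beta(x)\}$, where $\beta$ is Lipschitz and $\max\beta=0$. For almost every $h>0$, the conclusion of Theorem \ref{main} holds, with zero normal velocity on the walls,
\begin{enumerate}
\item for every linear mode, if $d=1$, or if $d=2$ and $L_1^2/L_2^2$ is irrational;
\item for every non-constant mode $\prod_i\cos(\pi n_ix_i/L_i)$, if $\beta=0$ and the $L_i$ are arbitrary.
\end{enumerate}
\end{cor}

\section{Tame estimates of covariant operators}

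Fix $h_0>0$ and $\lambda_0>0$. Put $y_*=h_0/2$ and $\Sigma=\TG\times(0,h_0)$. Let $k_0(x,x')$ be the smooth kernel of the non-negative operator $G_{y_*}-|D|\tanh(y_*|D|)$. The bottom will enter only through $k_0$.

Let $\mathcal P$ be the space of triples $p=(\mathsf A,k,b)$ of smooth complex functions, where $\mathsf A$ is a $(d+1)\times(d+1)$ matrix on $\T\times\overline\Sigma$, $k$ is defined on $\TG\times\TG$, and $b$ on $\T\times\TG$. We write $|p|_s$ for the $C^s$ norm and set $p_0=(\mathrm{Id},k_0,\lambda_0)$. At each time $t$, consider the form
\[
\mathcal D_p(\Phi,v)=\int_\Sigma\mathsf A\nabla_{x,y}\Phi\cdot\nabla_{x,y}\bar v+\iint k(x,x')\Phi(x',y_*)\bar v(x,y_*)\,dx\,dx'.
\]
For $p$ near $p_0$ it is coercive on the functions vanishing at $y=h_0$. Given $\phi$, let $\Phi\in H^1(\Sigma)$ have the trace $\phi$ at $y=h_0$ and satisfy $\mathcal D_p(\Phi,v)=0$ whenever $v(\cdot,h_0)=0$. Define $\cN(p)$ and $\cL(p)$ by
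\begin{equation}\label{defL}
\la\cN(p)\phi,v(\cdot,h_0)\ra=\mathcal D_p(\Phi,v)\quad(v\in H^1(\Sigma)),\qquad \cL(p)=-\partial_t\,b\,\partial_t-\cN(p).
\end{equation}

The translations $\mathsf t_\theta$, $\theta\in\R^{1+d}$, of the variables $(t,x)$ act on functions, on symbols and on $\mathcal P$; in $k$ both variables are translated. A map from a neighborhood of $p_0$ to a Fr\'echet space is called \emph{holomorphic} if it is continuous, and holomorphic on complex lines. By Cauchy's formula, a family of symbols is holomorphic as soon as its values are holomorphic and each of its seminorms is locally bounded.

\begin{defn}
A family of operators $T(p)$, defined near $p_0$, is \emph{covariant} if $T(\mathsf t_\theta p)=\mathsf t_\theta T(p)\mathsf t_\theta^{-1}$ for small $\theta$.

\textbf{I:} $\cO^m$ is the set of covariant families that are holomorphic with values in $\mathrm B(H^{s+m},H^s)$ for every $s\in\R$.

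\textbf{II:} $\Psi^m$ is the set of families $\Op(a(p))$ given by a holomorphic map $p\mapsto a(p)\in S^m$ with $a(\mathsf t_\theta p)=\mathsf t_\theta a(p)$. Computations in $\Psi^m$ are made on symbols.
\end{defn}

We have $\Psi^m\Psi^{m'}\subset\Psi^{m+m'}$ and $[\Psi^m,\Psi^{m'}]\subset\Psi^{m+m'-1}$. The class $\Psi^m$ is preserved by the time derivative $A\mapsto\dot A$, by the time average $A\mapsto\la A\ra$, and by taking the primitive with zero average of $A-\la A\ra$.

\begin{rem}\label{mixed}
Let $H^{s',s}$ be the space with norm $\|\la D_t\ra^{s'}\la D_x\ra^sf\|_0$. Elements of $\Psi^m$ map $H^{s',s+m}$ to $H^{s',s}$ for all $s',s$. An operator bounded on all $H^{s',s}$ is bounded on all $H^s$, because $H^s=H^{s,0}\cap H^{0,s}$ for $s\geq0$ and $H^s=H^{s,0}+H^{0,s}$ for $s\le0$. In particular $\Psi^m\subset\cO^m$ for $m\geq0$.
\end{rem}

Smooth tame maps are recalled in Appendix B.

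\begin{lem}\label{tame}
Let $T$ be covariant and holomorphic with values in $\mathrm B(H^m,H^0)$. There are $r\in\N$ and $\delta>0$ such that, for $|p-p_0|_r<2\delta$ and all integers $s\geq0$,
\begin{equation}\label{tameT}
\|T(p)f\|_s\le C_s\big(\|f\|_{s+m}+|p|_{s+r}\|f\|_m\big).
\end{equation}
The map $(p,f)\mapsto T(p)f$ is smooth tame for $|p-p_0|_r<\delta$.
\end{lem}

\begin{proof}
By continuity, $T$ is bounded on some ball $|p-p_0|_r<3\delta$. On the ball of radius $2\delta$, Cauchy's estimates give
\[
\|d^jT(p)[q_1,\dots,q_j]\|_{\mathrm B(H^m,H^0)}\le C_j|q_1|_r\cdots|q_j|_r .
\]
Differentiate the identity $\mathsf t_\theta(T(p)f)=T(\mathsf t_\theta p)\mathsf t_\theta f$ at $\theta=0$. This expresses $\partial^\alpha(T(p)f)$ as a sum of terms
\[
d^jT(p)[\partial^{\alpha_1}p,\dots,\partial^{\alpha_j}p]\,\partial^{\alpha_0}f,\qquad \alpha_0+\dots+\alpha_j=\alpha .
\]
Let $|\alpha|=s\geq1$ and $\nu=|\alpha_0|/s$. Since $|p|_r$ is bounded, interpolation bounds the $L^2$ norm of such a term by $C(|p|_{s+r}\|f\|_m)^{1-\nu}\|f\|_{s+m}^\nu$. This proves \eqref{tameT}. Smoothness and the tame estimates for $d^jT$ follow from \eqref{tameT} and Cauchy's formula at the points $p+\sum\zeta_iq_i$, $|\zeta_i|=\delta/(j|q_i|_r)$.
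\end{proof}

The next lemma is proved in Appendix B.

\begin{lem}\label{DN}
One has $\cN\in\Psi^1$. Its symbol $\mathsf n(p_0)$ is independent of $t$ and equals $|\xi|\tanh(h_0|\xi|)$ modulo $S^{-\infty}$.
\end{lem}

\begin{lem}\label{pull}
Let $X(t,\cdot)$ be a smooth periodic family of diffeomorphisms of $\TG$, and let $f(t,x)$ be smooth, with $X-x$ and $f-h_0$ small in $C^1$. Fix a smooth $\varphi(y)$ with $\varphi=0$ for $y\le y_*$ and $\varphi(h_0)=1$. Set
\[
\Xi(x,y)=(x,y)+\varphi(y)\big(X(t,x)-x,\ f(t,X(t,x))-h_0\big),
\]
$\mathsf A=\det(D\Xi)\,D\Xi^{-1}(D\Xi^{-1})^{\top}$ and $p=(\mathsf A,k_0,b)$. Then
\[
\la G(f)\vartheta,\vartheta\ra=\la\cN(p)\phi,\phi\ra,\qquad \phi(t,x)=\vartheta(t,X(t,x)).
\]
\end{lem}

\begin{proof}
Minimize the Dirichlet integral first below $y_*$, with the trace at $y_*$ fixed. By the definition of $k_0$, the region $\Omega\cap\{y<y_*\}$ may be replaced by $\TG\times(0,y_*)$ if the quadratic form of $k_0$ is added. The map $\Xi$ sends $\Sigma$ diffeomorphically onto $\{0<y<f\}$ and is the identity below $y_*$. Changing variables gives the form $\mathcal D_p$.
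\end{proof}

Taking $X=x$, we see that $\cN(p_0)=G_{h_0}$, that $G_h$ is analytic in $h$, and that $(f,\psi)\mapsto G(f)\psi$ is smooth tame for $f$ near $h_0$.

Finally, let $\GG$ be the finite group of the maps
\[
\gamma(t,x)=\Big(\pm t+\frac{\pi}{2}(1-\chi(g)),\ gx\Big),\qquad g\in\mathcal G .
\]
We call $f$ \emph{even} if $f\circ\gamma=f$, and \emph{odd} if $f\circ\gamma=\pm f$ with the sign appearing in $\gamma$, for all $\gamma\in\GG$. The group acts by pull-back $\gamma^*$ on functions and on $\mathcal P$, with $\mathsf A$ transforming as a tensor. It fixes $p_0$, and $\cL(\gamma^*p)=\gamma^*\cL(p)(\gamma^*)^{-1}$.

\section{Reduction of the order of the commutator}

In this section we construct an elliptic operator that almost commutes with $\cL$. The first lemma is the averaging of \cite{SL,BGMR} with zero unperturbed part. We only need its algebraic form, so no flows have to be estimated.

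\begin{lem}\label{aver}
Let $A\in\Psi^{1/2}$ and $n\in\N$. There is $Z\in\Psi^{1/2}$ with
\[
Z-\la A\ra\in\Psi^0,\qquad[\partial_t-A,Z]\in\Psi^{-n}.
\]
If $A(p_0)$ is independent of $t$, then $Z(p_0)=A(p_0)$.
\end{lem}

\begin{proof}
We work in the quotient of the Lie algebra $\C\partial_t\oplus\Psi^{1/2}$ by its ideal $\Psi^{-n}$. For $B\in\Psi^{1/2}$, the derivation $\operatorname{ad}B=[B,\cdot\,]$ sends $\partial_t$ to $-\dot B$ and $\Psi^m$ to $\Psi^{m-1/2}$. It is thus nilpotent, and the finite sum $e^{\operatorname{ad}B}$ is an automorphism.

Start from $A_0=0$ and $W_0=A$. Suppose that $A_j\in\Psi^{1/2}$ is independent of $t$ and that $W_j\in\Psi^{(1-j)/2}$. Let $B_j\in\Psi^{(1-j)/2}$ be the solution with zero average of the homological equation
\[
\dot B_j=\la W_j\ra-W_j .
\]
Then
\[
e^{\operatorname{ad}B_j}(\partial_t-A_j-W_j)=\partial_t-A_{j+1}-W_{j+1},\qquad A_{j+1}=A_j+\la W_j\ra .
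\]
Here $W_{j+1}$ is a sum of commutators of $B_j$ with elements of $\Psi^{1/2}$, so it belongs to $\Psi^{-j/2}$. After $2n+1$ steps we have an automorphism $\Theta$ with $\Theta(\partial_t-A)=\partial_t-A_*$, where $A_*$ is independent of $t$ and $A_*-\la A\ra\in\Psi^0$.

Put $Z=\Theta^{-1}A_*$, computed with truncated exponential series. Then $Z-A_*\in\Psi^0$, and $[\partial_t-A,Z]=\Theta^{-1}[\partial_t-A_*,A_*]=0$ in the quotient. If $A(p_0)$ is independent of $t$, all the $B_j(p_0)$ vanish.
\end{proof}

To apply this to a second order operator, write
\[
\cL=-b\cM,\qquad \cM=\partial_t^2+b_1\partial_t+W,\qquad b_1=b_t/b,\quad W=b^{-1}\cN .
\]
By Lemma \ref{DN} there is $C_0$ such that $\operatorname{Re}((\mathsf n+C_0)/b)\gtrsim\la\xi\ra$ for $p$ near $p_0$. Let $\varpi=((\mathsf n+C_0)/b)^{1/2}$, so that $\Op(\varpi^{\pm1})\in\Psi^{\pm1/2}$.

\begin{lem}\label{fact}
For any $n\in\N$ there are $A_\pm\in\pm\ii\Op(\varpi)+\Psi^0$ and $E_\pm\in\Psi^{-n}$ such that
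\begin{equation}\label{factor}
\cM=(\partial_t+b_1+A_\pm)(\partial_t-A_\pm)+E_\pm .
\end{equation}
Moreover, $A_+(p_0)=-A_-(p_0)$ is independent of $t$.
\end{lem}

\begin{proof}
For any $A$, \eqref{factor} holds with $E=\dot A+A^2+b_1A+W$. For $A=\pm\ii\Op(\varpi)$ we have $E\in\Psi^{1/2}$. Suppose $E=\Op(a)\in\Psi^m$ with $m\le1/2$, and add $B=\Op(\mp a/(2\ii\varpi))\in\Psi^{m-1/2}$ to $A$. The new error is
\[
(E+AB+BA)+\dot B+b_1B+B^2\in\Psi^{m-1/2}.
\]
Finitely many steps give \eqref{factor}. At $p_0$ we have $b_1=0$ and nothing depends on $t$. By induction, the two signs then give equal errors and opposite corrections.
\end{proof}

\begin{thm}\label{reg}
For any $s_1\in\N$ there are $\Lambda,\Lambda'\in\cO^2$ and $R\in\cO^{-2s_1}$ with the following properties for $p$ near $p_0$.

\textbf{(A)}: $\cL\Lambda-\Lambda'\cL=R$.

\textbf{(B)}: For $\rho\geq0$ and integers $|s|\le s_1$, the map $\Lambda+\rho^2:H^{s+2}\to H^s$ is invertible, and uniformly in $p$ and $\rho$,
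\[
\|(\Lambda+\rho^2)^{-1}f\|_{s+2}+\rho^2\|(\Lambda+\rho^2)^{-1}f\|_s\lesssim\|f\|_s .
\]
The same holds for $\Lambda'$.

\textbf{(C)}: If $p$ is $\GG$-invariant, then $\Lambda,\Lambda',R$ commute with $\GG$.
\end{thm}

\begin{proof}
Let $n$ be large. Take $A_\pm$ from Lemma \ref{fact}, and the corresponding $Z_\pm$ from Lemma \ref{aver}. We consider polynomials $\sum_{j\le3}C_j\partial_t^j$ with pseudo-differential coefficients. Such a polynomial is called \emph{negligible} if its coefficients belong to $\Psi^{-n+C}$, with $C$ an absolute constant.

\emph{Step 1: smoothing in $x$.} Since $A_+-A_-\in2\ii\Op(\varpi)+\Psi^0$, a finite Neumann series gives a two-sided inverse $Y\in\Psi^{-1/2}$ modulo negligible terms. Since $Z_++Z_-\in\Psi^0$, we have $Z_+^4-Z_-^4\in\Psi^{3/2}$. Put
\[
P=(Z_+^4-Z_-^4)Y\in\Psi^1,\qquad Q=Z_+^4-PA_+\in\Psi^2,\qquad \Lambda_1=P\partial_t+Q .
\]
Then $PA_\pm+Q-Z_\pm^4$ is negligible for both signs. Let $\Lambda_1'=\Lambda_1+2\dot P+[b_1,P]$. The coefficients of $\partial_t^3$ and $\partial_t^2$ cancel in
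\[
\cM\Lambda_1-\Lambda_1'\cM=R_1\partial_t+R_0 .
\]

Fix a sign, and write $\sim$ for congruence modulo negligible polynomials and left multiples of $\partial_t-A_\pm$. We have $\cM\sim0$ and $\Lambda_1\sim Z_\pm^4$. By \eqref{factor} and Lemma \ref{aver},
\[
\cM\Lambda_1\sim\cM Z_\pm^4\sim(\partial_t+b_1+A_\pm)[\partial_t-A_\pm,Z_\pm^4]\sim0 .
\]
Thus $R_1\partial_t+R_0\sim0$. Its remainder on right division by $\partial_t-A_\pm$, namely $R_1A_\pm+R_0$, is therefore negligible. Subtracting the two remainders and multiplying by $Y$ on the right shows that $R_1$ is negligible, and then so is $R_0$. Hence
\begin{equation}\label{step1}
\cL\Lambda_1-b\Lambda_1'b^{-1}\cL=\widetilde R,
\end{equation}
where $\widetilde R=-b(R_1\partial_t+R_0)$ is negligible.

\emph{Step 2: smoothing in $t$.} Set
\[
T=(1-\partial_t^2)^{-1}(1+b_1\partial_t+W),\qquad U=(1-\partial_t^2)^{-1}b^{-1}.
\]
Then $U\cL=1-T$, and $T$ maps $H^{s',s}$ to $H^{s'+1,s-1}$. With a constant $C_1\geq1$, define
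\[
\Lambda=\cL+\Lambda_1+C_1,\qquad
\Lambda'=\cL+b\Lambda_1'b^{-1}+\widetilde R\sum_{j=0}^{2s_1}T^jU+C_1,\qquad R=\widetilde RT^{2s_1+1}.
\]
Property (A) follows from \eqref{step1}. For large $n$, each $\widetilde RT^jU$ with $j\le2s_1$ is bounded on all $H^{s',s}$, and $R$ maps $H^{s',s}$ to $H^{s'+2s_1,s+2s_1}$. Remark \ref{mixed}, applied to these operators and to $\la D_{t,x}\ra^{2s_1}R$, gives $\Lambda,\Lambda'\in\cO^2$ and $R\in\cO^{-2s_1}$.

\emph{Step 3: symmetry and ellipticity.} At $p_0$ we have $Z_\pm=\pm A_+$. Thus $P=0$ and $Q=A_+^4=(E_+-W)^2$, with $W=\lambda_0^{-1}G_{h_0}$. Consequently both $\Lambda(p_0)$ and $\Lambda'(p_0)$ have the form
\begin{equation}\label{base}
\Lambda_0+C_1+(\text{order }1),\qquad \Lambda_0=-\lambda_0\partial_t^2-\lambda_0^{-2}\Delta_x ,
\end{equation}
where the last term does not depend on $C_1$.

Replace $\Lambda(p)$ by the average of $(\gamma^*)^{-1}\Lambda(\gamma^*p)\gamma^*$ over $\gamma\in\GG$, and do the same for $\Lambda'$ and $R$. This preserves (A) and \eqref{base}. It also preserves covariance, since $\GG$ normalizes the translations. Now (C) holds.

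The multiplier $(\Lambda_0+C_1+\rho^2)^{-1}$ satisfies the estimate in (B), and its norm from $H^s$ to $H^{s+1}$ is $O(C_1^{-1/2})$. Choose first $C_1$ large. Then take $p$ so close to $p_0$ that $\Lambda(p)-\Lambda(p_0)$ and $\Lambda'(p)-\Lambda'(p_0)$ are small in $\mathrm B(H^{s+2},H^s)$ for $|s|\le s_1$. A Neumann series gives (B).
\end{proof}

\section{Nash--Moser iteration}

\subsection{The existence theorem}

In this section $h_0$ and $\lambda_0$ satisfy the hypotheses of Lyapunov's theorem.

\textbf{(A1)} $\lambda_0>0$ is a simple eigenvalue of $G_{h_0}$ on $L^2_\chi$.

\textbf{(A2)} For no integer $\ell\geq2$ is $\ell^2\lambda_0$ an eigenvalue of $G_{h_0}$ on $L^2(\TG)$.

For $h$ near $h_0$, let $\lambda(h)$ be the continuation of $\lambda_0$ and $e_h$ its real normalized eigenfunction. The Riesz projection is analytic in $h$ on every Sobolev space, so $h\mapsto e_h\in C^\infty$ is smooth. Lemma \ref{freq} gives $\lambda'(h_0)>0$.

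Let $\cZ$ be the space of real $z=(\eta,\psi,\omega,c)$, where $\eta$ is smooth and even, $\psi$ is smooth and odd, and $\omega,c\in\R$. Consider the functional
\[
\cS(z)=\omega\Big(\la\psi,\eta_t\ra-\frac1{2\sqrt{\lambda(h)}}\Big)-\frac12\la G(h+\eps\eta)\psi,\psi\ra-\frac12\|\eta\|_0^2+c\la\eta,1\ra .
\]
By symmetry, its $L^2$ gradient maps $\cZ$ to $\cZ$. Suppose $\nabla\cS(z)=0$. By the Hamiltonian form of the equations \cite{Zak}, $\eps(\eta,\psi)(\omega t,x)$ then solves \eqref{ww} with $\mathfrak c=\eps c$. Moreover $\int\eta\,dx=0$, since this quantity is conserved and has zero time average. For $\eps=0$ there is the critical point
\[
z_0(h)=\big(\cos t\;e_h,\ -\lambda(h)^{-1/2}\sin t\;e_h,\ \lambda(h)^{1/2},\ 0\big).
\]
We set
\[
\cF(h,\eps,u)=\nabla\cS(z_0(h)+u).
\]
This map is smooth tame near $(h_0,0,0)$, and $\cF(h,0,0)=0$. We write $d\cF$ for its derivative in $u$.

\begin{thm}[The Existence Theorem]\label{exist}
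Assume \textup{(A1)} and \textup{(A2)}. There are an open interval $I\ni h_0$, a number $\eps_0\in(0,1)$ and a Borel set $\mathcal C\subset I\times(0,\eps_0)$ with
\begin{equation}\label{measC}
\meas\{h\in I:(h,\eps)\notin\mathcal C\}\lesssim|\log\eps|^{-2},\qquad0<\eps<\eps_0 .
\end{equation}
For $(h,\eps)\in\mathcal C$, the equation $\cF(h,\eps,u)=0$ has a solution $u\in\cZ$ with $\|u\|_s\le C_s\eps^{1/2}$ for all $s$.
\end{thm}

We call $(h,\eps,u)$ \emph{admissible} if
\[
h\in I=(h_0-\delta,h_0+\delta),\qquad|\eps|<\delta,\qquad u\in\cZ,\quad\|u\|_r<\delta .
\]
In Section 5.2 and in Lemma \ref{measure}, the integer $r$ is increased and $\delta$ is decreased finitely many times. The iteration uses their final values.

\subsection{The linearized equation}

Let $\cW$ be the space of $w=(\phi,\hat\omega,\hat c)$, with $\phi$ smooth and odd and $\hat\omega,\hat c\in\R$. Let $\cW^s$ be the closure of its complexification in the norm $\|\cdot\|_s$.

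\begin{lem}\label{hess}
At admissible points,
\begin{equation}\label{congr}
d\cF=\cT^*\begin{pmatrix}-\mathfrak a&0\\0&\bL\end{pmatrix}\cT,\qquad \bL=(\cL(p)\oplus0)+\mathbf F .
\end{equation}
Here $\cT$ is a bijection of $\cZ$, $\mathfrak a$ is an even function close to $1$, and $\bL$ is a symmetric operator on $\cW$. The coefficient $p$ is $\GG$-invariant and equals $p_0$ at $(h_0,0,0)$. The operator $\mathbf F$ has the form
\[
\mathbf Fw=\big(\hat\omega f_1+\hat cf_2,\ (\la\phi,f_1\ra,\la\phi,f_2\ra)+\mathsf M(\hat\omega,\hat c)\big),
\]
with smooth odd $f_1,f_2$ and a $2\times2$ matrix $\mathsf M$. All of $\mathfrak a,p,f_i,\mathsf M$, $\cT^{-1}$ and $(\cT^*)^{-1}$ are smooth tame in $(h,\eps,u)$.
\end{lem}

\begin{proof}
Write $z_0(h)+u=(\eta,\psi,\omega,c)$, $G=G(h+\eps\eta)$ and
\[
B=\eps\,\frac{G\psi+\eps\nabla\eta\cdot\nabla\psi}{1+\eps^2|\nabla\eta|^2},\qquad V=\eps(\nabla\psi-B\nabla\eta),\qquad \mathsf D=\omega\partial_t+V\cdot\nabla .
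\]
For a variation $\hat z=(\hat\eta,\hat\psi,\hat\omega,\hat c)$ put $\vartheta=\hat\psi-B\hat\eta$. The variation of the potential is harmonic, satisfies the bottom condition and has trace $\vartheta$. This gives the shape derivative formula \cite{Lan,ABZ}
\begin{equation}\label{shape}
d(G\psi)[\hat z]=G\vartheta-\dv(V\hat\eta).
\end{equation}
It follows that
\begin{align*}
d(\nabla_\psi\cS)[\hat z]&=\omega\hat\eta_t+\dv(V\hat\eta)-G\vartheta+\hat\omega\eta_t,\\
d(\nabla_\eta\cS)[\hat z]&=-\mathsf D\hat\psi+BG\vartheta-(1+B\dv V)\hat\eta-\hat\omega\psi_t+\hat c .
\end{align*}
Set $\mathfrak a=1+\mathsf DB$, $\varrho=\psi_t-B\eta_t$ and $Y=\mathsf D\vartheta+\hat\omega\varrho-\hat c$. Using the identity $2\la\hat\eta,\mathsf D(B\hat\eta)\ra=\int(\mathsf DB-B\dv V)\hat\eta^2$, we find
\begin{align*}
d^2\cS[\hat z,\hat z]&=-\int\mathfrak a\hat\eta^2-2\la\hat\eta,Y\ra-\la G\vartheta,\vartheta\ra+2\hat\omega\la\vartheta,\eta_t\ra\\
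&=-\int\mathfrak a\zeta^2+\int\frac{Y^2}{\mathfrak a}-\la G\vartheta,\vartheta\ra+2\hat\omega\la\vartheta,\eta_t\ra,
\end{align*}
where $\zeta=\hat\eta+Y/\mathfrak a$.

Next we straighten $\mathsf D$. Let $X^0(t,x)\in\R^d$ solve $\omega\partial_tX^0=V(t,X^0)$ with $X^0(0,x)=x$. Since $V(-t,x)=-V(t,x)$, uniqueness gives $X^0(-t,x)=X^0(t,x)$. Hence $X^0(\pi,x)=X^0(-\pi,x)$, and $X^0$ is $2\pi$-periodic in $t$.

The time average $\la X^0\ra$ defines a diffeomorphism of $\TG$ close to the identity. Put $X(t,\cdot)=X^0(t,\cdot)\circ\la X^0\ra^{-1}$, so that $X(\cdot,x)$ is the trajectory with mean position $x$. The group $\GG$ acts by affine maps and permutes the trajectories. Therefore $\cX(t,x)=(t,X(t,x))$ commutes with $\GG$.

Let $\phi=\vartheta\circ\cX$ and $J=\det\partial_xX$. Then $(\mathsf D\vartheta)\circ\cX=\omega\phi_t$. Let $p$ be given by Lemma \ref{pull}, with $f=h+\eps\eta$ and $b=\omega^2J/(\mathfrak a\circ\cX)$. We obtain $d^2\cS[\hat z,\hat z]=-\int\mathfrak a\zeta^2+\cQ(w)$, where
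\begin{equation}\label{Q}
\cQ(w)=\int\frac J{\mathfrak a\circ\cX}\big(\omega\phi_t+\hat\omega\,\varrho\circ\cX-\hat c\big)^2-\la\cN(p)\phi,\phi\ra+2\hat\omega\la\phi,J\,\eta_t\circ\cX\ra .
\end{equation}
Define $\cT\hat z=(\zeta,w)$ and let $\bL$ be the operator of $\cQ$. This gives \eqref{congr}.

The inverse of $\cT$ is given by $\vartheta=\phi\circ\cX^{-1}$, $\hat\eta=\zeta-Y/\mathfrak a$ and $\hat\psi=\vartheta+B\hat\eta$. Thus all the objects in the statement are built from $G$ and from the smooth tame operations listed in Appendix B.
\end{proof}

We fix the constants
\begin{equation}\label{const}
\begin{gathered}
\tau=d+2,\qquad\mu=4\tau+2,\qquad m=\tau+\mu+3,\\
\sigma=2m-\mu-2,\qquad s_1=2m+\mu+4 .
\end{gathered}
\end{equation}

\begin{defn}
Let $K\geq1$. An admissible point is \emph{$K$-non-resonant} if
\begin{equation}\label{NR}
\|v\|_0\le KN^\tau\big(\|\bL v\|_0+N^{-\sigma}\|v\|_{\sigma+2}\big)\qquad\forall N\geq1,\quad v\in\cW^{\sigma+2}.
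\end{equation}
\end{defn}

This condition loses derivatives. The smoothing obtained in Theorem \ref{reg} makes up for the loss.

\begin{prop}\label{inv}
At a $K$-non-resonant point, $d\cF$ is a bijection of $\cZ$. For each integer $s\geq0$ there are $C_s,c_s$, independent of the point and of $K$, such that
\begin{equation}\label{tameinv}
\|d\cF^{-1}f\|_s\le C_sK^{c_s}\big(\|f\|_{s+r}+\|u\|_{s+r}\|f\|_r\big).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{hess} it suffices to treat $\bL$. Take $\Lambda,\Lambda',R$ from Theorem \ref{reg}, and put $\bLa=\Lambda\oplus1$, $\bLa'=\Lambda'\oplus1$. These act on the spaces $\cW^s$ by (C), and
\[
\bL\bLa-\bLa'\bL=\bR,\qquad\bR=(R\oplus0)+\mathbf F\bLa-\bLa'\mathbf F .
\]
Uniformly at admissible points, $\bR$ is bounded from $\cW^{-s_1}$ to $\cW^{s_1}$, and $\bLa,\bLa'$ are bounded from $\cW^{s+2}$ to $\cW^s$ for $|s|\le s_1$.

\emph{Step 1: a smoothing operator adapted to $\bL$.} For $\rho\geq1$ set
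\[
\bJ=\rho^2(\bLa+\rho^2)^{-1},\qquad\bM=1-(1-\bJ^m)^m .
\]
A prime denotes the same expression in $\bLa'$. By (B), $\bJ$ has norm $O(1)$ on $\cW^s$ and norm $O(\rho^2)$ from $\cW^s$ to $\cW^{s+2}$. Also $1-\bJ=\rho^{-2}\bLa\bJ$. As polynomials in $\bJ$, the operator $\bM$ is divisible by $\bJ^m$, and $1-\bM$ by $1-\bJ$. Hence, for $w\in\cW^{-\mu}$,
\begin{equation}\label{M1}
\|\bM w\|_{\sigma+2}\lesssim\rho^{2m}\|w\|_{-\mu},\qquad\|(1-\bM)w\|_{-\mu-2}\lesssim\rho^{-2}\|w\|_{-\mu}.
\end{equation}

More precisely, $1-\bM=\rho^{-2m}\bLa^m\mathsf q(\bJ)$ for a fixed polynomial $\mathsf q$. The operation $\mathfrak d(Y)=\bL Y-Y'\bL$ satisfies
\[
\mathfrak d(Y_1Y_2)=\mathfrak d(Y_1)Y_2+Y_1'\mathfrak d(Y_2),\qquad\mathfrak d(\bLa)=\bR,\qquad\mathfrak d(\bJ)=-\rho^{-2}\bJ'\bR\bJ .
\]
So each term of $\mathfrak d(\bLa^m\mathsf q(\bJ))$ contains one factor $\bR$, at most $m$ factors $\bLa$ or $\bLa'$, and otherwise only bounded factors. The choice of $s_1$ gives
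\begin{equation}\label{M2}
\|\bL\bM w-\bM'\bL w\|_0\lesssim\rho^{-2m}\|w\|_{-\mu}.
\end{equation}

\emph{Step 2: an estimate in a low norm.} Let $w\in\cW^{-\mu}$ and $\bL w\in\cW^0$. Apply \eqref{NR} to $v=\bM w$ with $N=\rho^2$. Since $2\tau-2\sigma+2m=-2$, \eqref{M1} and \eqref{M2} give
\[
\|\bM w\|_0\lesssim K\big(\rho^{2\tau}\|\bL w\|_0+\rho^{-2}\|w\|_{-\mu}\big).
\]
For $j\geq0$ let $w_j$ be the part of $w$ with $2^j\le\la\ell,\xi\ra<2^{j+1}$. Take $\rho=4^j\rho_0$ with $\rho_0\geq1$. As $\mu=4\tau+2$,
\begin{align*}
\|w_j\|_{-\mu}&\lesssim2^{-j\mu}\|\bM w\|_0+4^j\|(1-\bM)w\|_{-\mu-2}\\
&\lesssim4^{-j}K\big(\rho_0^{2\tau}\|\bL w\|_0+\rho_0^{-2}\|w\|_{-\mu}\big).
\end{align*}
We sum over $j$ and let $\rho_0^2$ be a large multiple of $K$. The last term is absorbed, and
\begin{equation}\label{low}
\|w\|_{-\mu}\lesssim K^{\tau+1}\|\bL w\|_0 .
\end{equation}
In particular, $\bL$ is injective on $\cW^{-\mu}$.

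Let $f\in\cW^\mu$. By \eqref{low}, the functional $\bL v\mapsto\la v,f\ra$, defined for smooth $v$, is bounded in the $L^2$ norm. Since $\bL$ is symmetric, Riesz's theorem gives $w\in\cW^0$ with $\bL w=f$ and $\|w\|_0\lesssim K^{\tau+1}\|f\|_\mu$. We write $w=\bL^{-1}f$.

\emph{Step 3: high norms.} Put $U_s=1+\|u\|_{s+r}$. Apply Lemma \ref{tame} to $\Lambda'$, to $\la D_{t,x}\ra^\mu R$ and to $\Lambda^{-1}\in\mathrm B(H^{-2},H^0)$. Together with Lemma \ref{hess}, this gives
\begin{equation}\label{three}
\begin{aligned}
\|\bLa'f\|_{s+\mu}&\lesssim\|f\|_{s+\mu+2}+U_s\|f\|_2,\\
\|\bR w\|_{s+\mu}+\|\bLa^{-1}w\|_{s+2}&\lesssim\|w\|_s+U_s\|w\|_0 .
\end{aligned}
\end{equation}
We show by induction on even $s$ that
\begin{equation}\label{ind}
\|\bL^{-1}f\|_s\le C_sK^{c_s}\big(\|f\|_{s+\mu}+U_s\|f\|_\mu\big),\qquad f\in\cW^{s+\mu}.
\end{equation}
The case $s=0$ is Step 2. Assume \eqref{ind}, and let $f\in\cW^{s+\mu+2}$, $w=\bL^{-1}f$ and $g=\bLa'f+\bR w$. By \eqref{three} and \eqref{ind},
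\[
\|g\|_{s+\mu}+U_s\|g\|_\mu\lesssim K^{c_s+c_0}\big(\|f\|_{s+\mu+2}+U_s\|f\|_{\mu+2}\big).
\]
We have $\bL\bLa w=g$ and $\bLa w\in\cW^{-2}$. Injectivity gives $w=\bLa^{-1}\bL^{-1}g$. Now apply \eqref{three}, the estimate \eqref{ind} for $g$, and the interpolation inequality
\[
U_s\|f\|_{\mu+2}\lesssim U_{s+2}\|f\|_\mu+\|f\|_{s+\mu+2}.
\]
This yields \eqref{ind} for $s+2$. Thus $\bL^{-1}f$ is smooth when $f$ is, and by uniqueness it is real when $f$ is. Increasing $r$, we obtain \eqref{tameinv}.
\end{proof}

For a function $u$ of $h\in\cA\subset I$ we use the norms
\[
\|u\|_s^{\Lip}=\sup_{h}\|u(h)\|_s+\sup_{h\neq h'}\frac{\|u(h)-u(h')\|_s}{|h-h'|}.
\]
For fixed $\eps$, we write $\cF(u)$ for $h\mapsto\cF(h,\eps,u(h))$.

\begin{lem}\label{lip}
Let $0<\eps<\delta$ and $\|u\|^{\Lip}_{2r}<\delta/2$. Then $\|\cF(0)\|_r^{\Lip}\lesssim\eps$, and
\begin{gather}
\|\cF(u)\|_s^{\Lip}\lesssim1+\|u\|^{\Lip}_{s+r},\qquad\|d\cF(u)v\|^{\Lip}_r\lesssim\|v\|^{\Lip}_{2r},\label{F1}\\
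\|\cF(u+v)-\cF(u)-d\cF(u)v\|^{\Lip}_r\lesssim\big(\|v\|^{\Lip}_{2r}\big)^2\quad\text{if }\|v\|^{\Lip}_{2r}<\delta/2 .\label{F2}
\end{gather}
If $(h,\eps,u(h))$ is $K$-non-resonant for all $h\in\cA$, then \eqref{tameinv} holds in the Lipschitz norms.
\end{lem}

\begin{proof}
The first estimates follow from $\cF(h,0,0)=0$, Taylor's formula on the convex set of admissible points, and the tame bounds for the derivatives of $\cF$ of order at most three. For the last assertion put $L_h=d\cF(h,\eps,u(h))$. Then
\begin{equation}\label{res}
L_h^{-1}-L_{h'}^{-1}=L_h^{-1}(L_{h'}-L_h)L_{h'}^{-1},
\end{equation}
and $\|(L_{h'}-L_h)v\|_s\lesssim|h-h'|(\|v\|_{s+r}+\|u\|^{\Lip}_{s+r}\|v\|_r)$. Composing the three tame estimates gives the claim, with larger $r$ and $c_s$.
\end{proof}

\subsection{Proof of the existence theorem}

\subsubsection{Iterative lemma}

Set
\[
q=2r+1,\qquad N_0=\eps^{-1/(5q)},\qquad N_{n+1}=N_n^{3/2},\qquad K_n=(\log N_n)^2 .
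\]
Starting from $\cA_0=I$ and $u_0=0$, define
\[
\cA_{n+1}=\{h\in\cA_n:(h,\eps,u_n(h))\text{ is $K_n$-non-resonant}\},
\]
and on $\cA_{n+1}$,
\[
g_n=d\cF(u_n)^{-1}\cF(u_n),\qquad u_{n+1}=u_n-\Pi_{N_n}g_n .
\]

\begin{prop}[Iterative Lemma]\label{iter}
There is $\eps_0>0$ such that for $0<\eps<\eps_0$ these sequences are well defined, and the following hold on $\cA_n$.

\textbf{(A)}: $\|u_n-u_{n-1}\|^{\Lip}_{2r}\le N_{n-1}^{-3q}$ for $n\geq1$.

\textbf{(B)}: $\|\cF(u_n)\|^{\Lip}_r\le N_n^{-4q}$.

\textbf{(C)}: $1+\|u_n\|^{\Lip}_{9q+2r}\le N_n^{2q}$.

Moreover, for every $s$ there is $C_s$, independent of $n$ and $\eps$, such that
\begin{equation}\label{all}
\|u_{n+1}-u_n\|_s\le C_sN_n^{-5q/2}\quad\text{on }\cA_{n+1}.
\end{equation}
\end{prop}

\begin{proof}
For $n=0$, (C) is trivial and (B) follows from $C\eps\le\eps^{4/5}$. Assume the statements up to $n$. By (A), $\|u_n\|^{\Lip}_{2r}<\delta/2$ when $\eps_0$ is small. Put $b_n(s)=1+\|u_n\|^{\Lip}_{s+2r}$. Lemma \ref{lip} gives
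\[
\|g_n\|_0^{\Lip}\lesssim K_n^{c_0}N_n^{-4q},\qquad\|g_n\|_s^{\Lip}\lesssim K_n^{c_s}b_n(s).
\]
Hence
\begin{equation}\label{growth}
\|u_{n+1}-u_n\|^{\Lip}_{2r}\lesssim K_n^{c_0}N_n^{-3q-1},\qquad b_{n+1}(s)\le C_sK_n^{c_s}N_n^{q-1}b_n(s).
\end{equation}
Every power of $K_n$ is $o(N_n)$. So (A) and (C) hold for $n+1$ when $\eps_0$ is small. By \eqref{F1} and \eqref{F2}, for some constant $c$,
\begin{align*}
\|\cF(u_{n+1})\|^{\Lip}_r&\lesssim\|(1-\Pi_{N_n})g_n\|^{\Lip}_{2r}+\big(\|u_{n+1}-u_n\|^{\Lip}_{2r}\big)^2\\
&\lesssim K_n^c\big(N_n^{2r-9q}b_n(9q)+N_n^{-6q-2}\big)\lesssim K_n^cN_n^{-6q-1}.
\end{align*}
This gives (B), because $N_{n+1}^{-4q}=N_n^{-6q}$.

Now let $s$ be arbitrary. By \eqref{growth}, $b_{n+1}(s)\le N_n^qb_n(s)$ once $N_n$ exceeds a threshold depending only on $s$. The number of earlier steps, and the growth in each of them, are bounded in terms of $s$. Thus $b_n(s)\le C_sN_n^{2q}$, and so $\|u_{n+1}-u_n\|_{12s}\lesssim N_n^{3q}$. Interpolation with (A) gives \eqref{all}.
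\end{proof}

\subsubsection{Measure estimates}

\begin{lem}\label{measure}
Let $|\eps|<\delta$, and let $u$ be defined on a Borel set $\cA\subset I$ with $\|u\|_r^{\Lip}<\delta$. Then
\[
\meas\{h\in\cA:(h,\eps,u(h))\text{ is not $K$-non-resonant}\}\lesssim K^{-1}.
\]
\end{lem}

\begin{proof}
Introduce the energy norm
\[
\|w\|_E^2=\|w\|_0^2+\|\phi_t\|_0^2+\||D|^{1/2}\phi\|_0^2 .
\]
By \eqref{Q} and Lemma \ref{DN}, $\cQ$ is a bounded form for this norm. By Cauchy's estimates and Lemma \ref{hess}, its first and second derivatives in $(h,\eps,u)$ are bounded forms too, uniformly at admissible points, with $u$ measured in $\|\cdot\|_r$.

At $(h,0,0)$, formula \eqref{Q} becomes
\[
\cQ_h(w)=\lambda(h)\|\phi_t\|_0^2-\la G_h\phi,\phi\ra-4\hat\omega\la\phi,\sin t\;e_h\ra+\frac{\hat\omega^2}{2\lambda(h)}+\hat c^2 .
\]
Let $\bL_0$ be its operator at $h_0$. The odd functions have an orthogonal basis $\sin(\ell t)e(x)$, $\ell\geq1$, where $G_{h_0}e=\lambda_ee$ and $e\circ g=\chi(g)^\ell e$. Apart from $\sin t\;e_{h_0}$, these are eigenvectors of $\bL_0$. Their eigenvalues $\ell^2\lambda_0-\lambda_e$ are nonzero by (A1) and (A2). On the remaining directions $\sqrt2\sin t\;e_{h_0}$, $\hat\omega$, $\hat c$, the operator is
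\[
\begin{pmatrix}0&-\sqrt2&0\\-\sqrt2&1/(2\lambda_0)&0\\0&0&1\end{pmatrix},
\]
which is invertible. So $\bL_0$ has an orthonormal basis of smooth eigenvectors with nonzero eigenvalues.

Let $\kappa=\lambda'(h_0)/(2\lambda_0)>0$. The operators $G_{h_0}-|D|$ and $\partial_hG_h$ are bounded on $L^2$, by \eqref{comp} and Lemma \ref{freq}. Hence there are $c_*,C_*>0$ such that, at $h=h_0$,
\[
(\partial_h\cQ_h-\kappa\cQ_h)(w)\geq4c_*\|w\|_E^2-C_*\|w\|_0^2 .
\]
The unit ball of $\|\cdot\|_E$ is precompact in $L^2$. We can therefore choose a projection $\pi$ on finitely many eigenvectors of $\bL_0$, and then a number $\kappa_1>0$, such that
\[
C_*\|(1-\pi)w\|_0^2\le c_*\|w\|_E^2,\qquad C_*\|\pi w\|_0^2\le\kappa_1\|\bL_0\pi w\|_0^2 .
\]
Set
\[
\mathbf S_h=1+\tfrac12(h-h_0)(\kappa_1\bL_0\pi-\kappa),\qquad\cQ^\sharp(w)=\cQ(\mathbf S_hw),\qquad\bL^\sharp=\mathbf S_h\bL\mathbf S_h .
\]
At $(h_0,0,0)$ we get
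\[
\partial_h\cQ^\sharp(w)=(\partial_h\cQ_h-\kappa\cQ_h)(w)+\kappa_1\|\bL_0\pi w\|_0^2\geq3c_*\|w\|_E^2 .
\]
For small $\delta$, the lower bound $2c_*\|w\|_E^2$ holds at all admissible points. Since $\|u(h)-u(h')\|_r\le\delta|h-h'|$, we conclude that for $h>h'$ in $\cA$,
\begin{equation}\label{mono}
\cQ^\sharp_{(h,\eps,u(h))}(w)-\cQ^\sharp_{(h',\eps,u(h'))}(w)\geq c_*(h-h')\|w\|_0^2 .
\end{equation}

Let $N=2^j$, $j\geq0$, and $0<\alpha\le1$. The symmetric matrix $\Pi_N\bL^\sharp\Pi_N$ has size $O(N^{d+1})$. By \eqref{mono} and the min-max principle, each of its ordered eigenvalues increases on $\cA$ at rate at least $c_*$. The set where one of them has modulus below $\alpha N^{-\tau}$ thus has measure $O(\alpha/N)$. The union of these sets over $j$ has measure $O(\alpha)$. Outside it,
\[
\|\Pi_Nv\|_0\le\alpha^{-1}N^\tau\big(\|\bL^\sharp v\|_0+C\|(1-\Pi_N)v\|_2\big)
\]
for all dyadic $N$. This gives \eqref{NR} for $\bL^\sharp$, with a constant $O(1/\alpha)$. For small $\delta$, the maps $\mathbf S_h^{\pm1}$ are uniformly bounded on $\cW^0$ and $\cW^{\sigma+2}$, so the same is true for $\bL$. Take $\alpha=C/K$; if this exceeds $1$, the lemma is trivial.
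\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $\mathcal C=\{(h,\eps):0<\eps<\eps_0,\ h\in\bigcap_n\cA_n\}$. Condition \eqref{NR} is closed in $(h,\eps,u,K)$. By \eqref{res}, $d\cF^{-1}$ is continuous on the set where it holds with $K$ bounded. By induction, the sets $\{(h,\eps):h\in\cA_n\}$ and the maps $(h,\eps)\mapsto u_n$ are Borel. So $\mathcal C$ is Borel.

Lemma \ref{measure} gives
\[
\sum_n\meas(\cA_n\setminus\cA_{n+1})\lesssim\sum_nK_n^{-1}\lesssim|\log\eps|^{-2},
\]
which is \eqref{measC}. On $\mathcal C$, by \eqref{all}, $u_n$ converges in $C^\infty$ to some $u$ with $\|u\|_s\lesssim N_0^{-5q/2}=\eps^{1/2}$. By (B), $\cF(h,\eps,u)=0$.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
Fix one of the countably many analytic branches $\lambda(h)>0$ of eigenvalues on $L^2_\chi$. By Lemma \ref{freq}, (A2) holds at all but countably many of the levels $h_0$ at which this branch is simple. The levels satisfying (A1) and (A2) are covered by countably many of the intervals $I$ of Theorem \ref{exist}. It is therefore enough to treat almost every $h$ in one such interval.

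Let $\mathcal E=\mathcal E_h=\{\eps:(h,\eps)\in\mathcal C\}$. By Fubini's theorem and \eqref{measC},
\[
\int_I\int_{(0,\eps_0)\setminus\mathcal E_h}\frac{d\eps}\eps\,dh\lesssim\int_0^{\eps_0}\frac{d\eps}{\eps|\log\eps|^2}<\infty .
\]
For almost every $h$ the inner integral is finite. Then
\[
\rho^{-1}\meas\big((0,\rho)\setminus\mathcal E_h\big)\le\int_{(0,\rho)\setminus\mathcal E_h}\frac{d\eps}\eps\longrightarrow0\qquad(\rho\to0),
\]
which is \eqref{dens}.

It remains to improve the bound on $u$. By Lemma \ref{measure}, for almost every $h$ the point $(h,0,0)$ is $K$-non-resonant for some $K$. By Proposition \ref{inv}, $L=d\cF(h,0,0)$ is then an isomorphism of the Fr\'echet space $\cZ$. The equation reads
\[
u=\mathcal R(\eps,u),\qquad\mathcal R(\eps,u)=u-L^{-1}\cF(h,\eps,u),
\]
where $\mathcal R$ is smooth, $\mathcal R(0,0)=0$ and $d_u\mathcal R(0,0)=0$. Since $u=O(\eps^{1/2})$ in every norm, Taylor's formula gives $u=O(\eps)$ in every norm. If $u$ is a polynomial in $\eps$ up to $O(\eps^j)$, substitution in $\mathcal R$ shows that it is a polynomial up to $O(\eps^{j+1})$. The critical point $z_0(h)+u$ gives the required solution.
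\end{proof}

\begin{proof}[Proof of Corollary \ref{tank}]
(1) Extend $\beta$ to a Lipschitz function that is even and $2L_i$-periodic in each $x_i$. Let $\mathcal G$ be generated by the reflections $x_i\mapsto-x_i$, and let $\chi=1$. Invariant solutions are even about each wall, so their normal velocity vanishes there. The linear modes of the tank are the eigenfunctions in $L^2_\chi$. The eigenvalues of $|D|$ on this space are $\pi(\sum n_i^2/L_i^2)^{1/2}$, $n_i\geq0$, and they are simple under our hypothesis. Lemma \ref{freq}(3) and Theorem \ref{main} apply.

(2) Discard the variables with $n_i=0$, and take $\Gamma=\prod_i(2L_i/n_i)\Z$. Let $\mathcal G$ be generated by the reflections $x_i\mapsto-x_i$, with $\chi=1$, and the shifts $x_i\mapsto x_i+L_i/n_i$, with $\chi=-1$. Then $L^2_\chi$ is spanned by the functions $\prod_i\cos(\pi j_in_ix_i/L_i)$ with all $j_i$ odd. The given mode belongs to the lowest eigenvalue on this space, which is simple. The solutions from Theorem \ref{main} are even and $2L_i$-periodic in $x_i$, so they satisfy the wall conditions.
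\end{proof}

\section{Appendix A}

Here we collect the properties of the linear frequencies.

\begin{lem}\label{freq}
On $L^2(\TG)$, and on $L^2_\chi$, the positive eigenvalues of $G_h$, counted with multiplicity, are given by real analytic functions $\lambda_j(h)$ of $h\in(0,\infty)$. Moreover:
\begin{enumerate}
\item The operator $\partial_hG_h$ is smoothing, and $\lambda_j'(h)>0$.
\item Outside a countable set of $h$, one has $\lambda_j(h)\neq\ell^2\lambda_i(h)$ for all $i,j$ and all integers $\ell\geq2$.
\item If $|D|$ has simple spectrum on $L^2_\chi$, then so does $G_h$, outside a countable set of $h$.
\end{enumerate}
\end{lem}

\begin{proof}
The operators $G_h$ are self-adjoint with the fixed domain $H^1(\TG)$, have compact resolvent, and depend analytically on $h$. For such a family, the eigenvalues and an orthonormal basis of eigenvectors can be chosen analytic on the whole interval \cite[Theorem VII.3.9]{Kato}. By \eqref{comp}, the kernel consists of the constants.

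(1) Formula \eqref{shape}, for a constant variation of a flat surface, gives
\[
\partial_hG_h=|D|^2-G_h^2 ,
\]
which is smoothing. If $e$ is the normalized eigenfunction of $\lambda_j$, then $\lambda_j'=\|\nabla e\|_{L^2}^2-\lambda_j^2$. This is positive, because \eqref{comp} gives $\lambda_j<\la|D|e,e\ra\le\|\nabla e\|_{L^2}$.

(2) Let $\kappa_1\le\kappa_2\le\cdots$ be the positive eigenvalues of $|D|$ on the space considered. By \eqref{comp} and the min-max principle, the $n$-th positive eigenvalue of $G_h$ lies in
\begin{equation}\label{int}
\big[\kappa_n\tanh(h\kappa_n),\ \kappa_n\tanh((h+H)\kappa_n)\big].
\end{equation}
For $h\geq1$ these intervals lie in the set $\bigcup_n[\kappa_n\tanh\kappa_n,\kappa_n]$, which has finite measure. Each branch is continuous and increasing, so it has a finite limit $\lambda_j(\infty)$. For $h\geq1$ it meets only finitely many of the intervals \eqref{int}. Hence $\lambda_j(\infty)$ is one of the $\kappa_n$, and for large $h$ the branch lies in the corresponding interval. It follows that
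\[
\lim_{h\to\infty}h^{-1}\log\big(\lambda_j(\infty)-\lambda_j(h)\big)=-2\lambda_j(\infty).
\]
Suppose $\lambda_j=\ell^2\lambda_i$ identically. Comparing limits gives $\lambda_j(\infty)=\ell^2\lambda_i(\infty)$, and comparing rates gives $\lambda_j(\infty)=\lambda_i(\infty)$. Thus $\ell=1$. For $\ell\geq2$ the analytic function $\lambda_j-\ell^2\lambda_i$ therefore has countably many zeros.

(3) If the $\kappa_n$ are distinct, then by \eqref{int} distinct branches have distinct limits. So any two of them agree only on a countable set.
\end{proof}

\section{Appendix B}

\subsection{Properties of the Dirichlet--Neumann operator}

The pseudo-differential nature of this operator is classical. We include a proof because we need complex coefficients and holomorphic dependence.

\begin{proof}[Proof of Lemma \ref{DN}]
First replace $k$ by $0$. For $\xi\in\R^d$ put $\nabla^\xi=(\nabla_x+\ii\xi,\partial_y)$. Let $[f]_j$ be the sum of the $L^2(\T\times\Sigma)$ norms of $\partial_{t,x}^\alpha f$, $|\alpha|\le j$. We write $f=O(\la\xi\ra^a)$ if $[f]_j\le C_j\la\xi\ra^a$ for all $j$.

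Let $v$ vanish at $y=h_0$. Poincar\'e's inequality in $y$ and the identity $\ii\xi v=(\nabla_x+\ii\xi)v-\nabla_xv$ give
\begin{equation}\label{B1}
\la\xi\ra[v]_j\lesssim[\nabla^\xi v]_{j+1},\qquad\la\xi\ra\Big|\int g\bar v\Big|\lesssim[g]_1[\nabla^\xi v]_0 ,
\end{equation}
the second after an integration by parts. Suppose also that
\begin{equation}\label{B2}
\int\mathsf A\nabla^\xi v\cdot\overline{\nabla^\xi v'}=\int\big(f\cdot\overline{\nabla^\xi v'}+g\,\overline{v'}\big)
\end{equation}
for all $v'$ vanishing at $y=h_0$. Coercivity, difference quotients in $(t,x)$ and induction on $j$ yield
\begin{equation}\label{B3}
[\nabla^\xi v]_j\lesssim[f]_j+\la\xi\ra^{-1}[g]_{j+1}.
\end{equation}

Let $E=e^{(y-h_0)\la\xi\ra}$. Then $\partial_\xi^\gamma E=O(\la\xi\ra^{-1/2-|\gamma|})$ and $\partial_\xi^\gamma\nabla^\xi E=O(\la\xi\ra^{1/2-|\gamma|})$. Let $v$ solve \eqref{B2} with $f=-\mathsf A\nabla^\xi E$ and $g=0$. Put $\Phi_\xi=E+v$ and $F=(F_x,F_y)=\mathsf A\nabla^\xi\Phi_\xi$. We claim that
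\begin{equation}\label{B4}
\partial_\xi^\gamma v=O(\la\xi\ra^{-1/2-|\gamma|}),\qquad\partial_\xi^\gamma F=O(\la\xi\ra^{1/2-|\gamma|}).
\end{equation}
Differentiate $\int F\cdot\overline{\nabla^\xi v'}=0$ in $\xi$. With $\mathbf e_l$ the coordinate vectors, $\partial_\xi^\gamma v$ solves \eqref{B2} with
\[
f=-\mathsf A\Big(\partial_\xi^\gamma\nabla^\xi E+\ii\sum_l\gamma_l(\partial_\xi^{\gamma-\mathbf e_l}v)\,\mathbf e_l\Big),\qquad g=\ii\sum_l\gamma_l\,\partial_\xi^{\gamma-\mathbf e_l}F_l .
\]
By induction on $|\gamma|$, $f=O(\la\xi\ra^{1/2-|\gamma|})$ and $g=O(\la\xi\ra^{3/2-|\gamma|})$. So \eqref{B3} and \eqref{B1} prove \eqref{B4}.

For $\xi\in\Gamma^*$, the function $e^{\ii\xi\cdot x}\Phi_\xi$ is the extension of $e^{\ii\xi\cdot x}$. Testing \eqref{defL} with products of $E$ and functions of $x$ shows that $\cN$ has the symbol
\[
\int_0^{h_0}E\,\big(\la\xi\ra F_y-(\nabla_x+\ii\xi)\cdot F_x\big)\,dy .
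\]
It belongs to $S^1$ by \eqref{B4}, the Cauchy--Schwarz inequality in $y$, and Sobolev embedding in $(t,x)$. For $\mathsf A=\mathrm{Id}$ it equals $|\xi|\tanh(h_0|\xi|)$.

Now restore $k$. For $\xi\in\Gamma^*$ the extension of $e^{\ii\xi\cdot x}$ is $e^{\ii\xi\cdot x}\Phi_\xi+w$, where $w$ vanishes at $y=h_0$ and
\[
\mathcal D_p(w,v')=-\la g_\xi,v'(\cdot,y_*)\ra,\qquad g_\xi(t,x)=\int k(x,x')e^{\ii\xi\cdot x'}\Phi_\xi(t,x',y_*)\,dx' .
\]
By \eqref{B4}, all derivatives in $(t,x)$ of the trace $\Phi_\xi(\cdot,y_*)$ are bounded by $C\la\xi\ra^{1/2}$. Integration by parts in $x'$ shows that $g_\xi$ and its derivatives decay faster than any power of $\la\xi\ra$. Coercivity of $\mathcal D_p$ and difference quotients give the same decay for every $[\nabla_{x,y}w]_j$.

Test \eqref{defL} with products of $\varphi(y)$ and functions of $x$. We find that the change in $e^{-\ii\xi\cdot x}\cN e^{\ii\xi\cdot x}$ decays rapidly, with all its derivatives in $(t,x)$. Extending it from $\Gamma^*$ to $\R^d$ with a fixed bump function gives a symbol in $S^{-\infty}$.

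Each constant above depends only on the coercivity constants and on finitely many derivatives of $p$. The Lax--Milgram solutions are holomorphic in $p$, and the construction commutes with translations. Hence $\cN\in\Psi^1$.
\end{proof}

\subsection{Properties of tame maps}

We use the following facts from \cite[Part II, Sections 2.1--2.3]{Ham}. A continuous map $P$ between spaces of smooth functions on compact manifolds is \emph{tame} if near each point there is $r$ with $\|P(u)\|_s\le C_s(1+\|u\|_{s+r})$ for all $s$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. Sobolev norms and $C^s$ norms give the same notion. If a tame map is linear in a second argument $v$, then locally in $u$, for some $r$,
\[
\|P(u)v\|_s\le C_s\big(\|v\|_{s+r}+\|u\|_{s+r}\|v\|_r\big),
\]
and similarly for multilinear maps. Compositions of smooth tame maps are smooth tame. So are nonlinear differential operators, integrals, the composition of functions, and the inversion of diffeomorphisms.

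\begin{lem}
For a vector field $v(t,x)$ on $\TG$, let $\partial_tX=v(t,X)$ and $X(0,x)=x$, $|t|\le\pi$. The map $v\mapsto X-x$ is smooth tame near $0$.
\end{lem}

\begin{proof}
If $|v|_1\le1$, Gronwall's inequality bounds the first derivatives of $X$. The chain rule and interpolation then give $|v(t,X)|_s\le C_s(|v|_s+|X-x|_s)$, both at fixed $t$ and jointly in $(t,x)$. Gronwall's inequality bounds the $x$-derivatives of order at most $s$ of $X-x$ by $C_s|v|_s$. The equation and induction on $s$ give the same bound for mixed derivatives. So the map is tame. Its derivative in the direction $\hat v$ is
\[
\partial_xX(t,x)\int_0^t\big(\partial_xX(t',x)\big)^{-1}\hat v\big(t',X(t',x)\big)\,dt',
\]
which is a smooth tame function of $(X,\hat v)$. By induction, all derivatives are tame.
\end{proof}

\end{document}
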